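\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Cas}{\mathrm{Cas}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{Stability of 3-Sasakian manifolds}
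\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the second variation of the Einstein--Hilbert action on compact 3-Sasakian manifolds, using first-order operators and Casimirs. The Einstein operator has at most two negative eigenvalues. One is governed by the second Betti number, and the other is absent when the Reeb fields generate an action of $\SO(3)$. As an application, we construct in every dimension $4n+3\geq19$ a simply connected Einstein manifold of positive scalar curvature that is strictly stable, is stable under the Ricci flow, and is not locally homogeneous. In dimension seven we obtain infinitely many such manifolds with fundamental group $\ZZ_2$ in place of the trivial group. All of these examples carry real Killing spinors.
\end{abstract}

\section{Introduction}

An Einstein metric is called stable if the second variation of the Einstein--Hilbert action is non-positive on transverse traceless tensors. Stability has been studied since the work of Koiso \cite{Koiso}. When the scalar curvature is positive it is needed for the metric to attract nearby solutions of the normalised Ricci flow, and hence to model a generic singularity \cite{CHI,CaoHe,Kroencke}. Ricci-flat metrics with a parallel spinor are always stable \cite{DWW}, but stable metrics of positive scalar curvature are hard to find.

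For a long time the only known compact examples were locally symmetric. The first non-symmetric example was the homogeneous space $E_7/\mathrm{PSO}(8)$ \cite{SSW}, and further normal homogeneous examples followed \cite{Schwahn,LT}; see \cite{SS} for a survey. The proofs rely on harmonic analysis for a transitive group. To our knowledge it has remained open whether a stable compact Einstein manifold of positive scalar curvature must be locally homogeneous.

Manifolds with real Killing spinors are a natural place to look for a counterexample, but the evidence has pointed the other way. Sasaki--Einstein manifolds with $b_2>0$, nearly parallel $G_2$-manifolds with $b_3>0$, and nearly K\"ahler six-manifolds with $b_2+b_3>0$ are unstable \cite{SWW1,SWW2}, and many other examples are unstable for the Ricci flow \cite{GHP,WW}. We know of no simply connected manifold with a real Killing spinor, other than the round sphere, that had been shown to be stable under the flow.

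In this article we show that stable manifolds need not be locally homogeneous, and that Killing spinors do not force instability. We first determine the possible non-positive eigenvalues of the Einstein operator on an arbitrary compact 3-Sasakian manifold (Theorem \ref{thm:spectrum}). No homogeneity or curvature bound is assumed. It follows that, when the Reeb fields generate an action of $\SO(3)$, the metric is stable if and only if $b_2=0$. We then find simply connected, inhomogeneous, strictly stable examples in all dimensions $4n+3\geq19$ (Theorem \ref{thm:quotients}), and infinitely many strictly stable seven-manifolds that are not locally homogeneous (Theorem \ref{thm:seven}).

The method resembles the work of Charbonneau and Harland on nearly K\"ahler instantons \cite{CH}. They use a Killing spinor to turn a deformation problem into a question about a first-order operator. They then write the algebraic term in the square of that operator as a difference of Casimirs, so that representation theory decides which deformations can exist. We do the same for the Einstein operator, working with the complex structures that the Killing spinors induce on the cone. The Casimirs are those of $\Sp(1)$, which acts on every 3-Sasakian manifold, and this is why a transitive group is not needed. In dimension seven the problem reduces to the deformation operator of an instanton, to which their formula applies directly.

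Several other ingredients have precedents. The norm computation in Section \ref{sec:spectrum} is modelled on the unitarity bounds for superconformal algebras \cite{Minwalla}, and the resulting pattern is familiar from Kaluza--Klein theory on $\mathrm{SU}(3)/\mathrm{U}(1)$ \cite{FGT}. Related eigenvalue bounds were obtained in \cite{Homma} for quaternion-K\"ahler manifolds, and in \cite{NS} for functions on 3-Sasakian manifolds. Harmonic forms on 3-Sasakian manifolds were described in \cite{GS}, and infinitesimal Einstein deformations were related to twistor cohomology in \cite{vC}. Our examples come from the constructions of \cite{BGM} and \cite{Hitchin,GWZ}; what is new is their stability.

Section \ref{sec:geom} collects the identities that we need on the cone. Section \ref{sec:def} converts the stability problem into one about two-forms, and Section \ref{sec:spectrum} solves it. The examples are treated in Sections \ref{sec:quotients} and \ref{sec:seven}. Two computations are left to appendices.

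\section{Geometry of 3-Sasakian manifolds}
\label{sec:geom}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $4n+3$, with $n\geq1$. Its cone is $C=(0,\infty)\times M$ with the metric $g_C=\dd r^2+r^2g$, and we identify $M$ with $\{r=1\}$. The manifold is \emph{3-Sasakian} if $C$ is hyperk\"ahler, with parallel complex structures $I_1,I_2,I_3=I_1I_2$. In that case $\Ric_g=(4n+2)g$, the group $\pi_1(M)$ is finite, and $M$ has at least $n+2$ real Killing spinors. We refer to \cite{BG} for these facts and the other standard ones in this section.

The Euler field $E=r\partial_r$ satisfies $\nabla E=\mathrm{id}$. The Reeb fields $\xi_i=I_iE$ are Killing fields tangent to $M$. They satisfy $[\xi_1,\xi_2]=-2\xi_3$ and its cyclic permutations, and generate a locally free action of $\Sp(1)$. Let $\eta^i$ be the dual one-forms on $M$. On their common kernel, the \emph{horizontal} distribution, $\dd\eta^i$ is twice the K\"ahler form $\omega_i$.

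We identify vectors with covectors, and two-forms with skew endomorphisms. Forms are complexified when convenient. Let $D_i$ be the extension of $I_i$ to forms as a derivation, and put $\nabla_i=\nabla_{\xi_i}$. The Lie derivative along $\xi_i$ is $\LL_i=\nabla_i-D_i$. Since the $I_j$ are parallel,
\[ [\nabla_i,D_j]=0,\qquad [D_1,D_2]=2D_3,\qquad [\nabla_1,\nabla_2]=-2\nabla_3, \]
so we have two commuting actions of $\mathfrak{sp}(1)$. Write $V_l$ for the irreducible representation of dimension $l+1$. A form has \emph{type} $(l,j)$ if it lies in the isotypic component of $V_l$ for the $\nabla_i$ and in that of $V_j$ for the $D_i$. For two-forms $j$ is $0$ or $2$. The two-forms with $j=0$ make up the bundle $\s$ of skew endomorphisms that commute with every $I_i$.

The following is analogous to the Casimir identity of \cite[Section 4]{CH}.

\begin{lemma}\label{lem:casimir}
Let $A_i$ and $B_i$ be the actions on $V_1$ and $V_l$ of a basis of $\mathfrak{sp}(1)$ with structure constants $\pm2$. Then $\sum_iA_i\otimes B_i$ equals $-l$ on $V_{l+1}\subset V_1\otimes V_l$, and equals $l+2$ on $V_{l-1}$.
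\end{lemma}
\begin{proof}
The Casimir $\sum_iB_i^2$ equals $-l(l+2)$ on $V_l$, and $2\sum_iA_i\otimes B_i$ is the Casimir of the tensor product minus the Casimirs of its factors.
\end{proof}

Let the quaternions act on $TC$, with the imaginary units $\epsilon_i$ acting as $I_i$. For $q\in\HH$ and a local orthonormal frame $e_a$, define
\[ \dd_q=\sum_a(qe_a)\wedge\nabla_{e_a},\qquad \iota_q=\text{contraction with }qE. \]
A unit quaternion $q$ induces an isometric automorphism $\hat q$ of the exterior algebra, and $\dd_q=\hat q\,\dd\,\hat q^{-1}$ and $\iota_q=\hat q\,\iota_1\hat q^{-1}$. We extend to $q\in\HH_\CC=\HH\otimes_\RR\CC$ so that $\dd_q$ is linear in $q$, while $\iota_q$ and $\dd_q^*$ are conjugate-linear. Let $(\cdot,\cdot)$ be the Hermitian product on $\HH_\CC$, linear in its first argument, and let $\lambda_i$ and $\rho_i$ denote left and right multiplication by $\epsilon_i$.

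A form $\varphi$ on $C$ has \emph{weight} $w$ if $\LL_E\varphi=w\varphi$. All of the operators $D_i,\nabla_i,\dd_q,\iota_q$ preserve weights.

\begin{lemma}\label{lem:algebra}
For $p,q\in\HH_\CC$, the operator $\dd_p$ commutes with the Hodge Laplacian $\Delta_C$, and
\begin{gather}
\{\dd_p,\dd_q\}=0,\qquad\{\dd_p,\dd_q^*\}=(p,q)\Delta_C,\label{eq:kahler}\\
[D_i,\dd_p]=\dd_{\lambda_ip},\qquad[\nabla_i,\dd_p]=\dd_{\rho_ip}.\label{eq:weights}
\end{gather}
On forms of weight $w$,
\begin{equation}\label{eq:anti}
\{\iota_q,\dd_p\}=(p,q)\,w+\sum_i(\rho_ip,q)\nabla_i-\sum_i(\lambda_ip,q)D_i.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to consider $p,q\in\HH$. The first statement and \eqref{eq:kahler} are the K\"ahler identities for $\dd$ and $\dd^c$, conjugated by unit quaternions. The first identity in \eqref{eq:weights} holds because $D_i$ is parallel. Since $[\LL_i,\dd]=0$ and $[\LL_i,D_j]=-[D_i,D_j]$, it implies $[\LL_i,\dd_p]=\dd_{p\epsilon_i-\epsilon_ip}$. Adding the two gives the second identity.

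As $\nabla E=\mathrm{id}$,
\[ \{\iota_q,\dd_p\}=\nabla_{\bar pqE}+\sum_a(pe_a)\wedge\iota_{qe_a}, \]
where the last symbol is contraction with the vector $qe_a$. The sum is the derivation induced by $p\bar q$. The real parts of $\bar pq$ and $p\bar q$ contribute $(p,q)(\nabla_E+\deg)=(p,q)\LL_E$. Their $\epsilon_i$-components are $(\rho_ip,q)$ and $-(\lambda_ip,q)$ respectively.
\end{proof}

For forms on $C$ we write $\langle\cdot,\cdot\rangle$ for the integral over $M$ of the pointwise Hermitian product, with the $\dd r$-components included.

\begin{lemma}\label{lem:adjoint}
Let $\psi$ be an $s$-form and $\varphi$ an $(s+1)$-form, both of weight $w$. If $\dd_q^*\varphi=0$ for all $q$, then
\[ \langle\dd_p\psi,\varphi\rangle=(2w+4n+2-2s)\,\langle\psi,\iota_p\varphi\rangle. \]
\end{lemma}
\begin{proof}
By linearity and conjugation we may take $p=1$. Since $\dd^*\varphi=0$, the pointwise product of $\dd\psi$ and $\varphi$ is the divergence of a vector field whose radial component is the product of $\psi$ and $\iota_{\partial_r}\varphi$. The flux of this field through $\{r\}\times M$ is $r^{2w+4n+2-2s}\langle\psi,\iota_1\varphi\rangle$. Differentiate at $r=1$.
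\end{proof}

The last lemma of this section will be used to recognise inhomogeneous examples.

\begin{lemma}\label{lem:homog}
If $M$ is locally homogeneous, then every stabiliser of the $\Sp(1)$-action has order at most $2|\pi_1(M)|$.
\end{lemma}
\begin{proof}
It is enough to treat the universal cover, which is homogeneous. On the round sphere the action is free. Otherwise every Killing field is the sum of a combination of the $\xi_i$ and a field commuting with them \cite{Tanno}. The isometries commuting with $\Sp(1)$ therefore permute its orbits transitively, and every orbit is principal. A stabiliser then acts trivially on the horizontal space. It thus fixes the $\omega_i$, and so lies in $\{\pm1\}$.
\end{proof}

\section{Einstein metrics and deformations}
\label{sec:def}

Let $(M,g)$ be a closed Einstein manifold with $\Ric=\Lambda g$ and $\Lambda>0$. The \emph{Einstein operator} is $\Delta_E=\nabla^*\nabla-2\mathring R$, acting on symmetric two-tensors that are traceless and divergence-free (TT tensors). The metric is \emph{stable} if $\Delta_E\geq0$ and \emph{strictly stable} if $\Delta_E>0$.

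Suppose that $M$ is not a round sphere, and let $\mu_1$ be the first non-zero eigenvalue of the Laplacian on functions. The metric is linearly stable for Perelman's $\nu$-entropy if and only if $\Delta_E\geq0$ and $\mu_1\geq2\Lambda$ \cite{CaoHe}. If both inequalities are strict, then $g$ is a local maximum of the Yamabe functional \cite{BWZ} and is \emph{dynamically stable} \cite{Kroencke}. This means that the volume-normalised Ricci flow from any metric close to $g$ exists for all time and converges, modulo diffeomorphisms, to a nearby Einstein metric. By Koiso's rigidity theorem \cite{Koiso} the limit is homothetic to $g$.

From now on $M$ is 3-Sasakian. The Lichnerowicz Laplacian $\Delta_C$ of the cone agrees with the Hodge Laplacian on forms, and it commutes with parallel bundle maps. If $\alpha$ is a radially parallel tensor on $C$, then
\[ \Delta_C(r^{\sigma}\alpha)=r^{\sigma-2}\bigl(\Box-\sigma(\sigma+4n+2)\bigr)\alpha. \]
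This defines a self-adjoint elliptic operator $\Box$ over $M$, which also commutes with parallel bundle maps. Appendix \ref{app:cone} shows that
\begin{equation}\label{eq:boxTT}
\Box h=\Delta_Eh
\end{equation}
for the radially parallel extension of a TT tensor $h$. It also shows that on two-forms $r\,\dd r\wedge\gamma+r^2\beta$, with $\gamma$ and $\beta$ forms on $M$,
\begin{equation}\label{eq:boxforms}
\Box(\gamma,\beta)=\bigl(\Delta\gamma-2\dd^*\beta,\ \Delta\beta-8n\beta-2\dd\gamma\bigr).
\end{equation}

For $0\leq w\leq2$ we put
\[ \kappa(w)=(w-2)(w+4n),\qquad \UU_w=\{r^w\beta:\ \beta\in\Omega^2(M),\ \dd^*\beta=0,\ \Delta\beta=w(w+4n-2)\beta\}. \]
The function $\kappa$ increases from $-8n$ to $0$. Elements of $\UU_w$ are harmonic and coclosed on $C$, have weight $w$, and are annihilated by $\iota_1$. Let $\mathcal K$ be the space of two-forms $\nabla K$ on $C$, where $K$ is a Killing field of $M$ extended so as to commute with $E$.

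\begin{lemma}\label{lem:twoforms}
On two-forms, $\Box\geq-8n$. For $w<2$ the eigenspace with eigenvalue $\kappa(w)$ is $r^{2-w}\UU_w$, and the kernel is the orthogonal sum $\UU_2\oplus\mathcal K$. Every $\UU_w$ is preserved by the $D_i$ and the $\nabla_i$.
\end{lemma}
\begin{proof}
We apply the Hodge decomposition to \eqref{eq:boxforms}, noting that $b_1(M)=0$. On pairs $(\gamma,0)$ with $\gamma$ exact, $\Box=\Delta>0$. On pairs $(0,\beta)$ with $\beta$ coclosed, $\Box=\Delta-8n$, and $w(w+4n-2)-8n=\kappa(w)$.

The remaining pairs are spanned by $(\gamma,0)$ and $(0,\dd\gamma/\sqrt\nu)$, where $\gamma$ is coexact and $\Delta\gamma=\nu\gamma$. Bochner's formula gives $\nu\geq8n+4$, with equality exactly for Killing fields. On this span $\Box$ has matrix
\[ \begin{pmatrix}\nu&-2\sqrt\nu\\-2\sqrt\nu&\nu-8n\end{pmatrix}, \]
whose trace is positive and whose determinant is $\nu(\nu-8n-4)$. It is therefore non-negative, and its kernel consists of the forms $\dd(r^2\gamma)$ with $\gamma$ Killing. These make up $\mathcal K$.

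The $\LL_i$ preserve each $\UU_w$, and the $D_i$ preserve the eigenspaces of $\Box$. Since the $D_i$ are skew-adjoint, it only remains to see that they preserve $\mathcal K$. If $A=\nabla K$, then $\nabla_XA$ is a curvature endomorphism of $C$ and commutes with $I_i$. Hence $A'=[I_i,A]$ is parallel, and $A'=\nabla(A'E)\in\mathcal K$.
\end{proof}

A symmetric endomorphism $B$ of $TC$ determines three two-forms $\{B,I_i\}$. These determine $B$, since an endomorphism that anticommutes with $I_1$ and $I_2$ commutes with $I_3$.

\begin{proposition}\label{prop:reduction}
Let $h\neq0$ be a TT tensor with $\Delta_Eh=\kappa h$ and $\kappa\leq0$, and let $B$ be its radially parallel extension. Then $\kappa=\kappa(w)$ for some $w\in[0,2]$, and $r^{w-2}\{B,I_i\}\in\UU_w$ for each $i$.
\end{proposition}
\begin{proof}
By \eqref{eq:boxTT} the forms $\{B,I_i\}$ are eigenforms of $\Box$ with eigenvalue $\kappa$, and they do not all vanish. By Lemma \ref{lem:twoforms} we need only show that they are orthogonal to $\mathcal K$. Up to sign, $\langle\{B,I_i\},\nabla K\rangle$ equals $\langle B,\{I_i,\nabla K\}\rangle$, and $\{I_i,\nabla K\}=\LL_{I_iK}g_C$. The restriction of this Lie derivative to $TM$ has the form $\LL_Xg+fg$, which is orthogonal to TT tensors.
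\end{proof}

The same device deals with conformal variations; compare \cite{NS}.

\begin{proposition}\label{prop:functions}
If $M$ is not the round sphere, then $\mu_1\geq8n+8>2\Lambda$.
\end{proposition}
\begin{proof}
Let $f$ be an eigenfunction with eigenvalue $w(w+4n+2)$, where $0<w<2$. Then $F=r^wf$ is harmonic, and so are the closed two-forms $\dd(I_i\dd F)$ of weight $w$. By Lemma \ref{lem:twoforms} these lie in $\UU_w$. A closed form $r^w\beta$ with $w\neq0$ vanishes, so $\{\Hess F,I_i\}=0$ for all $i$. Thus $\Hess F=0$, which gives $w=1$ and $\Hess f=-fg$. By Obata's theorem $M$ is the round sphere.
\end{proof}

\section{The spectrum of the Einstein operator}
\label{sec:spectrum}

We now find the weights and types that can occur in $\UU_w$. By Lemma \ref{lem:twoforms} this space is preserved by every $\hat q$, so
\begin{equation}\label{eq:lowest}
\iota_qu=0,\qquad\dd_q^*u=0\qquad\text{for all }u\in\UU_w\text{ and }q\in\HH_\CC.
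\end{equation}
In particular the elements of $\UU_w$ are horizontal. By \eqref{eq:kahler}, the forms $\dd_pu$ and $\dd_{p'}\dd_pu$ are also annihilated by every $\dd_q^*$. Their norms can therefore be computed using Lemma \ref{lem:adjoint}.

Fix the unit vectors
\[ p=\tfrac1{\sqrt2}(1-\ii\epsilon_1),\qquad p'=\epsilon_2p, \]
where $\ii$ is the imaginary unit of $\CC$. With respect to $I_1$ we have $\dd_p=\sqrt2\,\bar\partial$, the operator $\iota_p$ is contraction with $\sqrt2\,E^{0,1}$, and $\dd_{p'}$ has bidegree $(1,0)$. Both $p$ and $p'$ have eigenvalue $\ii$ for $\rho_1$, while their eigenvalues for $\lambda_1$ are $\ii$ and $-\ii$. Writing $H=-\ii\nabla_1$ and $T=-\ii D_1$, Equation \eqref{eq:anti} gives
\begin{equation}\label{eq:pp}
\{\iota_p,\dd_p\}=w-H+T,\qquad\{\iota_{p'},\dd_{p'}\}=w-H-T.
\end{equation}
The mixed anticommutators $\{\iota_{p'},\dd_p\}$ and $\{\iota_p,\dd_{p'}\}$ are linear combinations of the $D_i$ alone.

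\begin{proposition}\label{prop:unitarity}
Suppose that $\UU_w$ contains a non-zero form of type $(l,j)$. Then $j=0$, and $(w,l)$ is one of
\[ (0,0),\qquad(1,1),\qquad(2,2),\qquad(2,0). \]
\end{proposition}
\begin{proof}
Put $c=2w+4n-2>0$. Consider the linear map $q\otimes u\mapsto\dd_qu$ on $\HH_\CC\otimes\UU_w$. By Lemma \ref{lem:adjoint} and Equations \eqref{eq:anti} and \eqref{eq:lowest}, its adjoint composed with itself is $c$ times
\[ \Gamma=w+\sum_i\rho_i\otimes\nabla_i-\sum_i\lambda_i\otimes D_i. \]
Hence $\Gamma\geq0$. The $\rho_i$ have the same structure constants as the $\nabla_i$, and the $\lambda_i$ the same as the $D_i$, and $\HH_\CC\cong V_1\otimes V_1$. If $j=2$, Lemma \ref{lem:casimir} shows that $\Gamma$ has the eigenvalue $w-l-4$ on $V_{l+1}\otimes V_1$. This is negative, so $j=0$.

Choose $u\neq0$ of type $(l,0)$ with $Hu=lu$. Then \eqref{eq:pp} gives
\begin{equation}\label{eq:level1}
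\|\dd_pu\|^2=\|\dd_{p'}u\|^2=c\,(w-l)\|u\|^2,
\end{equation}
so $w\geq l$. Suppose that $w>l$, and put $v=\dd_pu\neq0$. By \eqref{eq:weights}, $Hv=(l+1)v$ and $Tv=v$. Moreover $\iota_{p'}v=\{\iota_{p'},\dd_p\}u=0$, since $D_iu=0$. Applying Lemma \ref{lem:adjoint} once more,
\begin{equation}\label{eq:level2}
\|\dd_{p'}v\|^2=(2w+4n-4)(w-l-2)\|v\|^2.
\end{equation}
The first factor is positive because $w>0$. Thus either $w=l$ or $w\geq l+2$, and the result follows since $w\leq2$.
\end{proof}

\begin{theorem}\label{thm:spectrum}
Let $M$ be a closed connected 3-Sasakian manifold of dimension $4n+3\geq7$. The only possible non-positive eigenvalues of $\Delta_E$ on TT tensors are
\[ -8n,\qquad-(4n+1),\qquad0, \]
and their eigenspaces are isomorphic to $\RR^3\otimes\UU_0$, $\RR^3\otimes\UU_1$ and $\RR^3\otimes\UU_2$ respectively. The first has dimension $3b_2(M)$. On the second, the element $-1\in\Sp(1)$ acts as $-1$.
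\end{theorem}
\begin{proof}
Let $h$, $B$ and $w$ be as in Proposition \ref{prop:reduction}. Write $B=B_0+\sum_i\beta_iI_i$, where $B_0$ commutes with all the $I_i$ and the $\beta_i$ are sections of $\s$. Then $\{B,I_i\}=2B_0I_i-2\beta_i$, and $B_0I_i$ has $j=2$. By Proposition \ref{prop:unitarity}, $B_0=0$, $r^{w-2}\beta_i\in\UU_w$, and $w\in\{0,1,2\}$.

Conversely, let $r^{w-2}\beta\in\UU_w$. Then $\beta$ is a horizontal coclosed section of $\s$. Hence $\beta I_i$ is symmetric, traceless, divergence-free and tangent to $M$, and by \eqref{eq:boxTT} it is an eigentensor with eigenvalue $\kappa(w)$.

Finally, $\UU_0$ is the space of harmonic two-forms on $M$. On $\UU_1$ we have $\LL_i=\nabla_i$ and $l=1$, so $-1$ acts as $-1$; it also fixes the $I_i$.
\end{proof}

Together with Proposition \ref{prop:functions}, this gives:

\begin{corollary}\label{cor:betti}
Suppose that the action of $\Sp(1)$ on $M$ factors through $\SO(3)$. Then $M$ is stable if and only if $b_2(M)=0$, and in that case it is also linearly stable for the $\nu$-entropy.
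\end{corollary}

To prove strict stability we must also exclude $\UU_2$, and for this we use cohomology. The fields $E$ and $\xi_1$ generate a holomorphic action of $\CC^*$ on $(C,I_1)$. The quotient is the twistor space $Z$, a projective orbifold. Let $\FF^s_w$ be the holomorphic orbibundle on $Z$ whose local sections are the holomorphic $s$-forms of weight $w$ on $C$.

\begin{proposition}\label{prop:cohomology}
If $H^1(Z,\FF^1_w)=0$ for $w=0,1,2$ and $H^1(Z,\FF^2_2)=0$, then $M$ is strictly stable.
\end{proposition}
\begin{proof}
Suppose that some $\UU_w$ is non-zero, and choose $u$ as in the proof of Proposition \ref{prop:unitarity}.

If $w=l$, put $\varphi=u$. This form has bidegree $(1,1)$, and $\dd_p\varphi=0$ by \eqref{eq:level1}. If $(w,l)=(2,0)$, put $\varphi=\dd_{p'}u$. This form has bidegree $(2,1)$ and is non-zero by \eqref{eq:level1}. It satisfies $\dd_p\varphi=-\dd_{p'}\dd_pu=0$ by \eqref{eq:level2}, and $\iota_p\varphi=\{\iota_p,\dd_{p'}\}u=0$. By \eqref{eq:weights}, $H\varphi=\varphi$ and $T\varphi=-\varphi$.

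In both cases $\varphi$ is a non-zero $(s,1)$-form with
\[ \bar\partial\varphi=0,\qquad\iota_p\varphi=0,\qquad\LL_E\varphi=w\varphi,\qquad\LL_1\varphi=\ii(H-T)\varphi=\ii w\varphi. \]
It is therefore a Dolbeault cocycle on $Z$ with values in $\FF^s_w$. By hypothesis $\varphi=\dd_p\psi$ for some $(s,0)$-form $\psi$ of weight $w$. Lemma \ref{lem:adjoint} shows that $\|\varphi\|^2$ is a multiple of $\langle\psi,\iota_p\varphi\rangle=0$, a contradiction.
\end{proof}

\section{Stability of 3-Sasakian quotients}
\label{sec:quotients}

Let $n\geq4$, put $N=n+4$, and let $G=\mathrm{SL}_2(\CC)$, with Lie algebra $\g$. The representation
\[ \VV=\Sym^5\CC^2\oplus(\CC^2\otimes\CC^{N-3}) \]
of $\mathrm{SU}(2)\subset G$ is quaternionic, of quaternionic dimension $N$. We regard it as a flat hyperk\"ahler cone on which $I_1$ is multiplication by $\ii$. Let $\Omega$ be its holomorphic symplectic form, and let $\mu$ be the hyperk\"ahler moment map vanishing at the origin. The complex part of $\mu$ has components $\mu_\zeta(x)=\frac12\Omega(\zeta x,x)$ for $\zeta\in\g$.

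\begin{lemma}\label{lem:free}
The group $\mathrm{SU}(2)$ acts freely on $\mu^{-1}(0)\setminus\{0\}$.
\end{lemma}
\begin{proof}
The weights of a maximal torus on $\VV$ are $\pm1$, $\pm3$ and $\pm5$, and the last four have multiplicity one. The fixed space of a non-trivial element of the torus is therefore either zero or a single quaternionic line, on which the torus acts non-trivially. On such a line the moment map of the torus vanishes only at the origin.
\end{proof}

By 3-Sasakian reduction \cite{BGM}, the quotient $C=(\mu^{-1}(0)\setminus\{0\})/\mathrm{SU}(2)$ is the cone over a compact 3-Sasakian manifold $M_n$ of dimension $4n+3$.

We need an algebraic description of $C$. Let $Q\subset\VV$ be the scheme defined by the three quadrics $\mu_\zeta$, and let $R=\bigoplus_dR_d$ be its graded coordinate ring. Let $\mathcal N\subset\VV$ be the null cone of $G$, and put $Y=Q\setminus\mathcal N$. By the Kempf--Ness theorem and Lemma \ref{lem:free}, the non-zero closed $G$-orbits in $Q$ have trivial stabiliser. They have the largest possible dimension, so every orbit in $Y$ is closed. Consequently $Y$ is smooth of dimension $2N-3$, and $\pi\colon Y\to C$ is a principal $G$-bundle.

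\begin{lemma}\label{lem:depth}
We have $H^0(Y,\mathcal O)=R$ and $H^i(Y,\mathcal O)=0$ for $i=1,2,3$, in algebraic cohomology. The manifold $M_n$ is connected and simply connected.
\end{lemma}
\begin{proof}
By the Hilbert--Mumford criterion $\mathcal N=G\cdot\VV_+$, where $\VV_+$ is the sum of the positive weight spaces. This subspace has dimension $N$ and is preserved by a Borel subgroup. If $\zeta$ is a lowering operator, then $\mu_\zeta$ restricts to a non-degenerate quadric on the positive part of $\CC^2\otimes\CC^{N-3}$. Hence $\dim(Q\cap\VV_+)\leq N-1$ and $\dim(Q\cap\mathcal N)\leq N$.

It follows that $Q$ is a complete intersection of dimension $2N-3$, and that $Q\setminus Y$ has codimension at least $N-3\geq5$. As $Q$ is Cohen--Macaulay, the local cohomology of $\mathcal O_Q$ along $Q\setminus Y$ vanishes in degrees at most four. This proves the first statement. Since $R_0=\CC$, it also shows that $Y$ is connected.

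Each component of a 3-Sasakian manifold has finite fundamental group, so it remains to consider finite covers of $C$. Such a cover pulls back to a finite \'etale cover of $Y$. By Grothendieck's purity theorem \cite[Expos\'e X]{SGA2}, finite \'etale covers extend across closed subsets of codimension at least three in a local complete intersection. The cover thus extends to the cone $Q$, and is trivial. Since $\pi$ has connected fibres, the original cover is trivial too.
\end{proof}

\begin{proposition}\label{prop:vanishing}
The cohomology groups in Proposition \ref{prop:cohomology} vanish for $M_n$.
\end{proposition}
\begin{proof}
By GAGA on $Z$, the group $H^1(Z,\FF^s_w)$ is the weight $w$ part of the algebraic cohomology
\[ H^1(C,\Omega^s_C)=H^1(Y,\pi^*\Omega^s_C)^G. \]
The bundle $\pi^*\Omega^1_C$ is the only cohomology of the complex of trivial bundles
\begin{equation}\label{eq:monad}
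\g\longrightarrow\VV^*\longrightarrow\g^*
\end{equation}
on $Y$, placed in degrees $-1,0,1$. The first map sends $\zeta$ to $\dd\mu_\zeta$, and the second sends $\theta$ to $\zeta\mapsto\theta(\zeta x)$. Constant sections of the three terms have weights $2$, $1$ and $0$. Similarly $\pi^*\Omega^2_C$ is the only cohomology of the exterior square
\begin{equation}\label{eq:square}
\Sym^2\g\longrightarrow\g\otimes\VV^*\longrightarrow\Lambda^2\VV^*\oplus(\g\otimes\g^*)\longrightarrow\VV^*\otimes\g^*\longrightarrow\Sym^2\g^*,
\end{equation}
placed in degrees $-2,\dots,2$. Apply the hypercohomology spectral sequence and Lemma \ref{lem:depth}. In total degree one only $H^0(Y,\mathcal O)$ contributes. It therefore suffices to show that the complexes of $G$-invariant $R$-valued sections are exact in degree one, in the relevant weights.

By the Clebsch--Gordan formula, $\g\otimes\Sym^5\CC^2$ does not contain $\CC^2$, and $\g\otimes\CC^2$ does not contain $\Sym^5\CC^2$. Hence every invariant trilinear form on $\g\times\VV\times\VV$ is of the form
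\begin{equation}\label{eq:trilinear}
\Omega(A\zeta x,y),\qquad A\in\End_G(\VV)=\CC\oplus\mathfrak{gl}_{N-3}(\CC).
\end{equation}

\medskip\noindent\textbf{Case: $s=1$.} The term of degree one is $(R_w\otimes\g^*)^G$. It vanishes for $w=0,1$, since neither $\CC$ nor $\VV^*$ contains $\g$. For $w=2$ its elements are the maps $\zeta\mapsto\Omega(A\zeta x,x)$, by \eqref{eq:trilinear}. Such a map is the image of the invariant one-form $\theta(y)=\Omega(Ay,x)$.

\medskip\noindent\textbf{Case: $s=2$, $w=2$.} The term of degree one is $(R_1\otimes\VV^*\otimes\g^*)^G$, which consists of the forms \eqref{eq:trilinear}. Write $A=A_++A_-$, where $A_+$ is self-adjoint and $A_-$ is skew-adjoint for $\Omega$. The form \eqref{eq:trilinear} for $A_+$ is the contraction of the invariant two-form $\Omega(A_+\cdot,\cdot)$ with $\zeta x$, so it is a coboundary.

The endomorphism $A_-$ lies in $\mathfrak{so}_{N-3}(\CC)$ and vanishes on $\Sym^5\CC^2$. On $\CC^2$ we have $\zeta^2=-\det\zeta$. The differential of \eqref{eq:trilinear} is therefore
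\[ \zeta\longmapsto\Omega(A\zeta x,\zeta x)=\det\zeta\cdot\Omega(A_-x,x). \]
The quadric $\Omega(A_-x,x)$ is $G$-invariant, whereas the quadrics in the ideal of $Q$ form a copy of $\g$. So the differential vanishes in $R$ only if $A_-=0$. Every cocycle is thus a coboundary.
\end{proof}

\begin{theorem}\label{thm:quotients}
For every $n\geq4$, the closed Einstein manifold $M_n$ of dimension $4n+3$ is simply connected, has positive scalar curvature, and carries real Killing spinors. It is strictly stable and dynamically stable under the Ricci flow, and it is not locally homogeneous.
\end{theorem}
\begin{proof}
Strict stability follows from Propositions \ref{prop:cohomology} and \ref{prop:vanishing}. Let $x_1\in\Sym^5\CC^2$ have weight $5$, and let $x_2=y\otimes z$, where $y\in\CC^2$ has weight $-1$ and $z\neq0$ is a null vector in $\CC^{N-3}$. Scale them so that $5|x_1|^2=|x_2|^2$. Then $x=x_1+x_2$ lies in $\mu^{-1}(0)$.

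Multiplication by $e^{\ii\pi/3}$, followed by $\mathrm{diag}(e^{\ii\pi/3},e^{-\ii\pi/3})\in\mathrm{SU}(2)$, fixes $x$. The corresponding point of $M_n$ is therefore fixed by an element of $\Sp(1)$ of order six. By Lemmas \ref{lem:homog} and \ref{lem:depth}, $M_n$ is not locally homogeneous. In particular it is not a round sphere, so Proposition \ref{prop:functions} gives $\mu_1>2\Lambda$, and dynamical stability follows.
\end{proof}

\section{Stability in dimension seven}
\label{sec:seven}

When $n=1$, the quotient $X=M/\Sp(1)$ is an Einstein orbifold with $\Ric=12g$. We orient it so that the $\omega_i$ are self-dual; then $W^+=0$. The forms $\eta^i$ define a connection $A$ with self-dual curvature, that is, an instanton. The bundle associated with $V_2$ is $\Lambda^+\otimes\CC$ with its Levi-Civita connection. For each $l$ we have the elliptic operator
\[ \DD_l=(\dd_A^*,\sqrt2\,\dd_A^-)\colon\Omega^1(X;V_l)\longrightarrow\Omega^0(X;V_l)\oplus\Omega^-(X;V_l). \]
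It is the Dirac operator of $X$ twisted by $S^-\otimes V_l$, and $\DD_2$ is the deformation operator of the instanton \cite{AHS}.

\begin{lemma}\label{lem:seven}
If $\DD_2$ is surjective, then $\UU_2=0$. The space $\UU_0$ consists of the pull-backs of the closed anti-self-dual forms on $X$.
\end{lemma}
\begin{proof}
Let $r^w\beta\in\UU_w$ have type $(l,0)$. Then $\beta$ is horizontal and anti-self-dual. By Frobenius reciprocity for $\Sp(1)$, it corresponds to a collection of elements of $\Omega^-(X;V_l)$. Write $\dd_H$ for the horizontal part of $\dd$, which corresponds to $\dd_A$.

Since $\beta$ is orthogonal to the $\dd\eta^i$, we have $\dd^*\beta=\dd_H^*\beta$. So $\dd_H^*\beta=0$, and by anti-self-duality $\dd_H\beta=0$. It follows that $\dd\beta=\sum_i\eta^i\wedge\LL_i\beta$, and
\begin{equation}\label{eq:rayleigh}
\|\dd\beta\|^2=l(l+2)\|\beta\|^2.
\end{equation}
The eigenvalue of $\beta$ is $w(w+2)$, so $w=l$. Thus $\beta$ is built from elements of $\ker\DD_w^*$.
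\end{proof}

\begin{proposition}\label{prop:rigid}
If $X$ does not have constant curvature, then $\ker\DD_2=0$.
\end{proposition}
\begin{proof}
The Schr\"odinger--Lichnerowicz formula reads
\[ \DD_2^*\DD_2=\nabla^*\nabla+12-2F\llcorner, \]
where $F$ is the curvature of $\Lambda^+$. Since $W^+=0$, this curvature is pointwise the same as on the sphere $\Sp(2)/\Sp(1)^2$ of radius $\frac12$. There the Casimir of the relevant factor $\Sp(1)$ is $\Cas(V_l)=-2l(l+2)$. The formula of \cite[Section 4]{CH} gives
\[ -2F\llcorner=\Cas(V_1)+\Cas(V_2)-\Cas(V_1\otimes V_2). \]
This equals $8$ on $V_3$ and $-16$ on $V_1$. Thus $\DD_2^*\DD_2$ is $\nabla^*\nabla+20$ on $S^-\otimes V_3$, and is $\nabla^*\nabla-4$ on $S^-\otimes V_1\cong T^*X\otimes\CC$.

A non-zero element of the kernel therefore yields a real one-form with Hodge eigenvalue $16$. Coclosed one-forms have eigenvalue at least $24$, so this form is $\dd f$ with $\Delta f=16f$. This is the case of equality in Lichnerowicz's estimate, and $\Hess f=-4fg$. Differentiating gives $W(\cdot,\cdot)\nabla f=0$. The tensor $W$ takes values in anti-self-dual two-forms, which are non-degenerate unless they vanish. So $W=0$ away from the critical points of $f$. These are isolated, and hence $X$ has constant curvature.
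\end{proof}

For each $k\geq3$, Hitchin \cite{Hitchin} constructed an Einstein orbifold $O_k$ with positive scalar curvature and $W^+=0$. Its underlying space is $S^4$, and it is singular along a Veronese surface $\RR P^2$, with cone angle $2\pi/k$. The frame bundle $H_k$ of $\Lambda^+$ is a smooth 3-Sasakian manifold with fundamental group $\ZZ_2$. The universal cover of $H_{2m-1}$ is two-connected and has $\pi_3=\ZZ_m$ \cite{GWZ}. In Appendix \ref{app:index} we show that on $O_k$
\begin{equation}\label{eq:index}
\int p_1=-2(1-k^{-2}),\qquad\mathrm{ind}\,\DD_2=0,\qquad\mathrm{Vol}(H_k)=\frac{\pi^4(k+1)}{12k^2}.
\end{equation}

\begin{theorem}\label{thm:seven}
For every $k\geq3$, the Einstein seven-manifold $H_k$ is strictly stable and dynamically stable under the Ricci flow, and it is not locally homogeneous. These manifolds realise infinitely many homotopy types, and their volumes tend to zero while $\Ric=6g$.
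\end{theorem}
\begin{proof}
We have $\UU_0=0$ by Lemma \ref{lem:seven}, because $H^2(S^4;\RR)=0$. We have $\UU_1=0$ because the action factors through $\SO(3)$. By \eqref{eq:index} the curvature of $O_k$ is not constant, so $\DD_2$ is injective by Proposition \ref{prop:rigid}. Having index zero, it is surjective, and $\UU_2=0$.

Stability now follows from Theorem \ref{thm:spectrum} and Proposition \ref{prop:functions}. Points over the singular surface have stabilisers of order $2k>4$ in $\Sp(1)$, so $H_k$ is not locally homogeneous by Lemma \ref{lem:homog}.
\end{proof}

The hypothesis on the action in Corollary \ref{cor:betti} cannot be dropped. For odd $k\geq3$, the universal cover of $H_k$ is the frame bundle of $S^+$ and has $b_2=0$. Appendix \ref{app:index} shows that $\mathrm{ind}\,\DD_1=-2$. The cokernel gives coclosed two-forms on the cover that satisfy \eqref{eq:rayleigh} with $l=1$. Hence some $\UU_w$ with $w\leq1$ is non-zero, and $-5$ is an eigenvalue of $\Delta_E$. We do not know of a simply connected stable example in dimension seven that is not homogeneous.

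\appendix
\begin{center}\Large\textbf{Appendices}\end{center}

\section{The Laplacian on a cone}
\label{app:cone}

Let $h$ be a symmetric tensor on $M$, extended to be radially parallel. Along $M$, for $X$ tangent to $M$,
\[ \nabla^C_Xh=\nabla_Xh-h(X)\otimes\dd r-\dd r\otimes h(X). \]
The tangential part of the rough Laplacian is therefore $\nabla^*\nabla h+2h$. Its other components are multiples of $\delta h$ and $\mathrm{tr}\,h$. By the Gauss equation $\mathring R^Ch=\mathring Rh+h$ when $h$ is traceless. This proves \eqref{eq:boxTT}.

For an $s$-form $\varphi=r^w\beta+r^{w-1}\dd r\wedge\gamma$ on a cone of dimension $m=4n+4$,
\begin{align*}
\dd\varphi&=r^w\dd\beta+r^{w-1}\dd r\wedge(w\beta-\dd\gamma),\\
\dd^*\varphi&=r^{w-2}\bigl(\dd^*\beta-(w+m-2s)\gamma\bigr)-r^{w-3}\dd r\wedge\dd^*\gamma.
\end{align*}
For $s=2$ these give
\begin{multline*}
\Delta_C\varphi=r^{w-2}\bigl(\Delta\beta-w(w+4n-2)\beta-2\dd\gamma\bigr)\\
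+r^{w-3}\dd r\wedge\bigl(\Delta\gamma-(w-2)(w+4n)\gamma-2\dd^*\beta\bigr).
\end{multline*}
Equation \eqref{eq:boxforms} is the case $w=2$.

\section{Indices on the Hitchin orbifolds}
\label{app:index}

Let $\Sigma=\RR P^2$ be the singular surface of $O_k$. Let $x$ and $y$ be the Euler forms of its tangent bundle and its orbifold normal bundle, both twisted by the orientation of $\Sigma$. Then $\int_\Sigma x=1$. The topological normal Euler number of $\RR P^2\subset S^4$ is $\pm2$, so $\int_\Sigma y=\pm2/k$.

We use Kawasaki's index theorem \cite{Kawasaki}. For the Euler characteristic and the signature it gives
\[ \int e=2-(1-k^{-1})\int_\Sigma x=1+k^{-1},\qquad\int p_1=-(k-k^{-1})\int_\Sigma y. \]
Since $W^+=0$ we have $\int p_1\leq0$. Hence $\int_\Sigma y=2/k$ and $\int p_1=-2(1-k^{-2})$. The Chern--Weil formula gives $\int(2e+p_1)=24\,\mathrm{Vol}(O_k)/\pi^2$, and the generic fibre of $H_k$ has volume $\pi^2$. This proves the volume formula in \eqref{eq:index}.

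The bundles $S^\pm$ have formal roots $\frac12(x\pm y)$ and their negatives. For the operator $\DD_l$, Kawasaki's theorem reads
\[ \mathrm{ind}\,\DD_l=\int\Bigl(2+\frac{p_1}6-\frac e2\Bigr)\ch(V_l)+\frac1k\sum_{t=1}^{k-1}\int_\Sigma\frac{\cosh(u_t-x/2)}{\sinh u_t}\,\ch_t(V_l). \]
Here $u_t=y/2+\ii\phi_t$, where the $t$-th element of the isotropy group rotates the normal plane through the angle $2\phi_t$, and $\ch_t$ is its equivariant Chern character. As a check, for $l=0$ the right hand side equals $-1$, which is $b_1-b_0-b^-$.

\medskip\noindent\textbf{Case: $l=2$.} Take $\phi_t=\pi t/k$. We have $\ch(V_2)=3+p_1+2e$ and $\ch_t(V_2)=1+2\cosh(x+2u_t)$. The first integral is
\[ \frac52\int(p_1+e)=-\frac52+\frac5{2k}+\frac5{k^2}. \]
The part of degree two in the surface integrand is
\[ x\Bigl(\frac32+\cos2\phi_t\Bigr)+y\Bigl(\frac3{2\sin^2\phi_t}+2\cos2\phi_t\Bigr). \]
Since $\sum_t\cos2\phi_t=-1$ and $\sum_t\sin^{-2}\phi_t=(k^2-1)/3$, the surface contributes
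\[ \frac1k\Bigl(\frac{3(k-1)}2-1\Bigr)+\frac2{k^2}\Bigl(\frac{k^2-1}2-2\Bigr)=\frac52-\frac5{2k}-\frac5{k^2}. \]
Hence $\mathrm{ind}\,\DD_2=0$.

\medskip\noindent\textbf{Case: $l=1$, $k$ odd.} The isotropy group lifts uniquely to $\Sp(1)$, and we take $\phi_t=2\pi t/k$. We have $\ch(V_1)=2+p_1/4+e/2$ and $\ch_t(V_1)=2\cosh(u_t+x/2)$. The first integral is $\frac56\int p_1$. The part of degree two in the surface integrand is $y(\cos\phi_t\sin^{-2}\phi_t+\cos\phi_t)$. The two terms in brackets sum over $t$ to $-(k^2-1)/6$ and $-1$. Hence
\[ \mathrm{ind}\,\DD_1=-\frac53(1-k^{-2})-\frac2{k^2}\Bigl(\frac{k^2-1}6+1\Bigr)=-2. \]

\end{document}
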